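# A Subspace Theorem for one-dimensional periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Schmidt's Subspace Theorem, with $p$-adic factors, from linear forms with algebraic coefficients to linear forms whose coefficients are periods of dimension one. It follows that every irrational real 1-period has superlinear block complexity in every integer base. Thus the digits of $\pi$ and $\log 2$ are not generated by a finite automaton. The Thue–Morse constant, $\sum 2^{-2^n}$ and Champernowne's constant are not 1-periods. We also obtain optimal linear independence measures for abelian integrals over $\mathbb Q$, and irrationality exponent 2 for the irrational values of the Beta function at positive rational points.

## 1. Introduction

Kontsevich and Zagier [KZ, Problem 3] asked for an explicit number that is not a period. Yoshinaga [Yo] proved that real periods are elementary real numbers and constructed a non-period by diagonalization. Tent and Ziegler [TZ] lowered his complexity bound.

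Upper bounds of this kind exclude only numbers that are hard to compute. To exclude familiar numbers, one must show that an irrational period cannot be too simple. Irrational periods are expected to be normal [Ad]. We prove a complexity lower bound for all periods of dimension one.

Fix $\overline{\mathbb Q}\subset\mathbb C$. Algebraic groups are connected and commutative. A **1-period** is a number $\beta(\lambda)$, where $G$ is an algebraic group over $\overline{\mathbb Q}$, $\beta$ is a linear form on $\operatorname{Lie}G$ over $\overline{\mathbb Q}$, and $\lambda\in\operatorname{Lie}G_{\mathbb C}$ satisfies $\exp\lambda\in G(\overline{\mathbb Q})$; see [HW].

The 1-periods form a $\overline{\mathbb Q}$-vector space. It contains the integrals of algebraic differentials on curves over $\overline{\mathbb Q}$ along paths with algebraic endpoints. Hence it contains the algebraic numbers and their logarithms, $\pi$, and abelian integrals of all three kinds. By integrating $y\,dx$ along the boundary, it also contains the area of every bounded plane region defined by polynomial inequalities over $\mathbb Q$.

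Let $p(\xi,b,n)$ be the number of distinct blocks of length $n$ in the base-$b$ expansion of $\xi$.

**Theorem 1.** *Let $\xi$ be an irrational real number such that $\xi$ or $\pi\xi$ is a 1-period. Then, for every integer $b\ge2$,*
$$\lim_{n\to\infty}p(\xi,b,n)/n=\infty .$$
*In particular, no irrational automatic or Sturmian number is a 1-period. Examples are the Thue–Morse constant, $\sum_n2^{-2^n}$ and $\sum_n2^{-\lfloor n\sqrt2\rfloor}$. Champernowne's constant $0.123456789101112\ldots$ is not a 1-period either.*

### The Subspace Theorem

A **datum** $(G,Y,\beta)$ in $n$ variables consists of:

- an algebraic group $G$ over $\mathbb Q$;
- a finitely generated Galois-stable subgroup $Y\subset G(\overline{\mathbb Q})$;
- a $\mathbb Q$-linear map $\mathbb Q^n\to(\operatorname{Lie}G)^\vee$, written $x\mapsto\beta_x$.

The group $\Lambda=\exp^{-1}(Y)\subset\operatorname{Lie}G_{\mathbb C}$ is free of finite rank. Each $\lambda\in\Lambda\otimes\mathbb Q$ gives a complex linear form $L_\lambda(x)=\beta_x(\lambda)$. The $\overline{\mathbb Q}$-span of these forms is called a **period space**. Its dimension is always taken over $\overline{\mathbb Q}$, and may exceed $n$. We write $\|x\|$ and $\|x\|_p$ for the real and $p$-adic maximum norms.

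**Theorem 2.** *Let $\mathcal P_1,\dots,\mathcal P_k$ be nonzero period spaces of dimensions $N_1,\dots,N_k$, in disjoint blocks of variables $x^{(1)},\dots,x^{(k)}$. Let $L_1,\dots,L_N$ be any $\overline{\mathbb Q}$-basis of $\mathcal P_1\oplus\dots\oplus\mathcal P_k$. Let $S$ be a finite set of primes and $\varepsilon>0$. Then all but finitely many nonzero solutions $x=(x^{(1)},\dots,x^{(k)})\in\mathbb Z^n$ of*
$$\prod_{j=1}^N|L_j(x)|\ \prod_{p\in S}\prod_{l=1}^k\|x^{(l)}\|_p^{N_l}\ \le\ \|x\|^{-\varepsilon}\tag{1}$$
*lie in a finite union of proper subspaces of $\mathbb Q^n$.*

For $k=1$, $S=\emptyset$, $G=\mathbb G_a^n$, $Y=\mathbb Z^n$ and $\beta_x(z)=x\cdot z$, this is Schmidt's theorem [Sc].

**Corollary 3.** *Suppose $L,L_1,\dots,L_r$ span a period space of dimension $N$, and let $\varepsilon>0$. For all $x\in\mathbb Z^n$ with $L(x)\neq0$,*
$$|L(x)|\prod_{j=1}^r\max(1,|L_j(x)|)\gg\|x\|^{-\varepsilon},\qquad |L(x)|\gg\|x\|^{-(N-1)-\varepsilon}.$$

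A **Beta value** is a number $B(a,a')$ with $a,a'\in\mathbb Q_{>0}$, such as $1$ or $\pi$. For an integer $x\ne0$, let $x^*=|x|\prod_{p\in S}|x|_p$ be its part prime to $S$.

**Corollary 4.** *Let $\xi_0$ be a Beta value and $\xi_1,\dots,\xi_k$ any 1-periods. There is an integer $N$ such that, for every finite $S$ and every $\varepsilon>0$,*
$$|x_0\xi_0+\dots+x_k\xi_k|\gg(x_1^*\cdots x_k^*)^{-N}\|x\|^{-\varepsilon}$$
*whenever $x\in\mathbb Z^{k+1}$, $x_1\cdots x_k\ne0$, and the left side is nonzero.*

Write $\mu$ for the irrationality exponent.

**Corollary 5.** *In the following inequalities, $x$ is an integer vector at which the linear form is nonzero.*

1. *Let $C$ be a smooth geometrically irreducible affine curve over $\mathbb Q$, with regular differentials $\omega_1,\dots,\omega_n$ over $\mathbb Q$. Let $Z\subset C(\overline{\mathbb Q})$ be finite and Galois-stable, and let $N$ be the rank of $H_1(C(\mathbb C),Z;\mathbb Z)$. For every class $\gamma$ in this group,*
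$$\Big|\sum_j x_j\int_\gamma\omega_j\Big|\gg\|x\|^{-(N-1)-\varepsilon}.$$
2. *Let $\mathbf K,\mathbf E$ be the complete elliptic integrals of the first and second kind, with rational squared modulus in $(0,1)$. Then $\mu(\mathbf E/\mathbf K)=2$ and $|x_0+x_1\mathbf K+x_2\mathbf E|\gg\|x\|^{-2-\varepsilon}$.*
3. *Every irrational real algebraic multiple of a quotient of two Beta values has irrationality exponent 2. An example is $\Gamma(1/5)^2/\Gamma(2/5)$.*
4. *For positive rational $a_j$ and algebraic $\alpha_j$,*
$$\Big|x_0+\sum_{j=1}^n x_j(\log a_j+\alpha_j\pi)\Big|\prod_{j=1}^n\max(1,|x_j|)\gg\|x\|^{-\varepsilon}.$$

By Dirichlet's theorem, the exponent in part 1 is optimal when $n=N$ and the integrals are real and linearly independent over $\mathbb Q$. The exponents in part 2 are optimal for the same reason.

The constants are ineffective. We do not treat periods of higher dimension, and we do not show that the numbers in Theorem 1 lie outside the full ring of periods.

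### Previous results

For algebraic $\xi$, the limit in Theorem 1 is due to Adamczewski and Bugeaud [AB]. For general 1-periods, Baker's method gives lower bounds $\|x\|^{-c}$ with large exponents depending on heights [Ga], which exclude Liouville numbers. Lairez and Sertöz [LS] showed that a certain tower-type Liouville number is not a quotient of periods of a quartic surface over $\overline{\mathbb Q}$.

In 2026 OpenAI proved $\mu(\pi)=2$ [OA]. That method has since given:

- exponent 2 for logarithms of positive rationals [LJZ] and for real periods of CM elliptic curves over $\mathbb Q$ [CC1];
- the optimal exponent for linear forms in $1$ and logarithms of rationals [Ch];
- height-independent exponents for linear forms in logarithms of positive algebraic numbers [CC2];
- Ridout's theorem for $\pi$, with the consequence $\limsup p(\pi,b,n)/n\ge2$ [Yu].

Theorem 2 contains these results. To my knowledge, Theorem 1 is new even for $\pi$ and $\log2$.

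### Method

From [OA] we take interpolation determinants [La] with separated simplex weights, the truncation of primitives, and the passage from a curve inequality to nefness. The zero estimate also follows ideas of [EV, Ph, Fa, Na]. Comparing the number of interpolation points with the number of analytic leaves through them appears for tori in [CC2]. Gains at finite places appear for $\pi$ in [Yu].

The main new step is to interpolate at about $K^N$ division points $\exp(\lambda/K)$, where $N=\operatorname{rank}\Lambda$. Their heights are polynomial in $\log K$, and all their conjugates stay in a compact set. If $j$ of the linear forms are small, the leaves through these points fall into $O(K^{N-j})$ tight clusters. We use all these scales at once. A Weil restriction then allows bases over $\overline{\mathbb Q}$.

The one transcendence result used to prove Theorem 2 is Wüstholz's analytic subgroup theorem [Wü, HW]: *if $W\subset\operatorname{Lie}G$ is a $\overline{\mathbb Q}$-subspace, $\lambda\in W_{\mathbb C}$ and $\exp\lambda\in G(\overline{\mathbb Q})$, then $\lambda\in\operatorname{Lie}G'_{\mathbb C}$ for an algebraic subgroup $G'$ over $\overline{\mathbb Q}$ with $\operatorname{Lie}G'\subset W$.*

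## 2. Consequences of Theorem 2

### Examples of period spaces

Period spaces are stable under direct sums and under rational linear substitutions of the variables.

Let $C,Z,\omega_j$ be as in Corollary 5(1). Take the generalized Jacobian of $C$ for a sufficiently large Galois-stable modulus at infinity. Let $Y$ be the group of classes of degree-zero divisors supported on $Z$. By [Se1, Ch. V], $\Lambda$ is the image of $H_1(C(\mathbb C),Z;\mathbb Z)$ under integration. So the forms $\sum x_j\int_\gamma\omega_j$ span a period space.

Call a $\overline{\mathbb Q}$-subspace $\mathcal Q\subset\mathbb C$ **full** if $\mathcal Qx$ is a period space in one variable. A finite sum of full spaces is full.

Every 1-period $\beta(\lambda)$ lies in a full space. Indeed, let $G$ and $\beta$ be defined over a number field $F$. Use $\operatorname{Res}_{F/\mathbb Q}G$, the form $\operatorname{Tr}_{F/\mathbb Q}\circ\beta$, and the group generated by the conjugates of $\exp(\lambda,0,\dots,0)$.

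The line $\overline{\mathbb Q}B(a,a')$ is full. By the functional equation, either $B(a,a')$ is rational or we may assume $0<a,a'<1$. Let $e$ be a common denominator of $a,a'$. On the curve $u^e+v^e=1$, take $Z=\{uv=0\}$ and the regular differential $e\,u^{ea-1}v^{ea'-e}du$. The curve retracts onto the preimage of $[0,1]$ under $u^e$, so the lifts of $[0,1]$ generate the relative homology. The integral over each lift is a root of unity times $B(a,a')$.

### Proof of Corollary 3

We use induction on $n$ and may assume $L\neq0$. From $L,L_1,\dots,L_r$ select a basis containing $L$. Theorem 2 gives the first inequality outside a finite set and finitely many proper subspaces. The finite set only affects the constant. On each subspace, parametrize the integer points and use the induction hypothesis. The second inequality follows from the first, applied to a basis. ∎

### Proof of Corollary 5

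Apply Corollary 3 to the following spaces.

1. Use the period space of the curve.
2. On $y^2=(1-t^2)(1-at^2)$, the forms $dt/y$ and $(1-at^2)dt/y$ have no residues. Their closed periods therefore span a period space of dimension at most 2, which contains $x_1\mathbf K+x_2\mathbf E$. Use this space and its direct sum with $\overline{\mathbb Q}x_0$. The ratio $\mathbf E/\mathbf K$ is irrational by Schneider's theorem; see [HW].
3. Use $\overline{\mathbb Q}Bx_1\oplus\overline{\mathbb Q}B'x_2$, where $B,B'$ are the two Beta values.
4. Use $\mathbb G_a\times\mathbb G_m^n$, with $Y$ generated by $(1,a_1,\dots,a_n)$. The period space is spanned by $x_0+\sum x_j\log a_j$ and $\pi x_1,\dots,\pi x_n$. ∎

### Proof of Corollary 4

Choose a full space $\mathcal Q$ containing $\xi_0,\dots,\xi_k$, with basis $q_1,\dots,q_N$. We prove the inequality, with this $N$, for all $\xi_1,\dots,\xi_k\in\mathcal Q$. We allow the variable $x_0$ to be absent, and use induction on the number of variables. Let $L\neq0$ be the linear form in question.

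If $x_0$ is present, apply Theorem 2 to $\overline{\mathbb Q}\xi_0x_0\oplus\bigoplus_{l\ge1}\mathcal Qx_l$, with the basis consisting of $L$ and all $q_jx_l$ for $l\ge1$. If $x_0$ is absent, use $\bigoplus_{l\ge1}\mathcal Qx_l$ and exchange one of the $q_jx_l$ for $L$. In both cases the left side of (1) is $\ll|L(x)|(x_1^*\cdots x_k^*)^N$.

This proves the claim outside finitely many hyperplanes. On each hyperplane, eliminate $x_0$ if it occurs in the equation, and another variable otherwise. The new coefficients lie in $\mathcal Q$, and the coefficient of $x_0$ is unchanged if $x_0$ remains. Since every $x_l^*\ge1$, the induction hypothesis completes the proof. ∎

### Proof of Theorem 1

Choose $\xi_0\in\{1,\pi\}$ such that $\xi_0\xi$ is a 1-period. Suppose $p(\xi,b,n)\le cn$ for an integer $c$ and infinitely many $n$. For each such $n$, there are $0\le r<r'\le cn$ such that the blocks of length $n$ following positions $r$ and $r'$ agree. Thus, for some integer $z$,
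$$0<|b^{r'}\xi-b^r\xi-z|\le b^{-n}.$$
Multiply by $\xi_0$ and apply Corollary 4, with $S$ the set of primes dividing $b$ and $\varepsilon=1/(2c)$. This bounds the middle term below by a constant times $b^{-n/2}$, a contradiction.

Automatic sequences have complexity $O(n)$ [Co], and Sturmian sequences have complexity $n+1$. This gives the second assertion.

Now let $\xi$ be Champernowne's constant, which is irrational. The integers with fewer than $k$ digits occupy its first $n_k\le k10^{k-1}$ places. Modulo $\mathbb Z$,
$$10^{n_k}\xi\equiv\sum_{j\ge0}(10^{k-1}+j)10^{-k(j+1)}+O\big(10^{-9k10^{k-1}}\big).$$
The series is rational, with denominator dividing $(10^k-1)^2$. For $x_1=10^{n_k}(10^k-1)^2$, the distance from $x_1\xi$ to $\mathbb Z$ is therefore $\ll10^{2k-9k10^{k-1}}$. With $S=\{2,5\}$ we have $x_1^*\le10^{2k}$. If $\xi$ were a 1-period, this would contradict Corollary 4 with $\varepsilon=1$. ∎

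## 3. Reduction to rational bases

The core of the paper is the following statement.

**Proposition 6.** *Let $(G,Y,\beta)$ be a product of $k$ data whose groups $\Lambda_l$ have ranks $N_l\ge1$. Let $\lambda_1,\dots,\lambda_N$ be a basis of $\Lambda\otimes\mathbb Q$, where $N=\sum N_l$. Let $x_1,x_2,\ldots\in\mathbb Z^n$ satisfy $w_i:=\lceil\log\|x_i\|\rceil\to\infty$, and put $\beta_i=\beta_{x_i}$. Assume:*

*(a) for every nonzero $\lambda\in\Lambda$, we have $\beta_i(\lambda)\ne0$ for all large $i$;*

*(b) there are real numbers $\mu_j,\nu_{p,l}\ge0$ such that*
$$|\beta_i(\lambda_j)|\ll e^{(1-\mu_j)w_i},\qquad\|x_i^{(l)}\|_p\le e^{-\nu_{p,l}w_i}\quad(p\in S).$$

*Then $\sum_j\mu_j+\sum_{p,l}N_l\nu_{p,l}\le N$.*

Call a datum **faithful** if $\lambda\mapsto L_\lambda$ is injective on $\Lambda$.

**Lemma 7.** *Let $\mathcal P$ be a period space of dimension $N$, and fix a finite subset of $\mathcal P$. For every sufficiently large Galois number field $E$, there is a faithful datum whose forms span, over $\mathbb Q$, an $N$-dimensional $E$-vector space containing that subset.*

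*Proof.* Let $(G,Y,\beta)$ define $\mathcal P$. For large $E$, the $E$-span $\mathcal P_E$ of the $L_\lambda$ has dimension $N$ and contains the subset. Let $a\in E$ generate a normal basis over $\mathbb Q$.

Put $G'=\operatorname{Res}_{E/\mathbb Q}G_E$. Then $Y'=\prod_\sigma Y$ is a Galois-stable subgroup of $G'(\overline{\mathbb Q})=\prod_\sigma G(\overline{\mathbb Q})$, where $\sigma$ runs over the embeddings of $E$. On $\operatorname{Lie}G'=\operatorname{Lie}G\otimes E$, put $\beta'_x(z\otimes e)=\beta_x(z)\operatorname{Tr}(ae)$. The form attached to $(\lambda_\sigma)\in\Lambda'=\prod_\sigma\Lambda$ is $\sum_\sigma\sigma(a)L_{\lambda_\sigma}$. These forms span $\mathcal P_E$ over $\mathbb Q$.

Let $G_0$ be the largest connected subgroup of $G'_{\overline{\mathbb Q}}$ whose Lie algebra is killed by all $\beta'_x$. It is Galois-stable, hence defined over $\mathbb Q$. By the analytic subgroup theorem, the kernel of $\lambda'\mapsto L_{\lambda'}$ is $\Lambda'\cap\operatorname{Lie}G_{0,\mathbb C}$.

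Pass to $G'/G_0$ and the image of $Y'$. Since the exponential of $G_0$ is surjective, the new group of logarithms is the image of $\Lambda'$. The resulting datum is faithful and has the same forms. ∎

*Proof of Theorem 2, assuming Proposition 6.* Apply Lemma 7 to each $\mathcal P_l$ and the components of the $L_j$, with one field $E$ of degree $d$. The new groups $\Lambda_l$ have ranks $dN_l$. If $a_1,\dots,a_d$ is a basis of $E$, the forms $a_rL_j$ correspond to a basis $\lambda_1,\dots,\lambda_{dN}$ of $\Lambda\otimes\mathbb Q$. The $d$-th power of (1) gives
$$\prod_{j=1}^{dN}|\beta_x(\lambda_j)|\prod_{p,l}\|x^{(l)}\|_p^{dN_l}\ll\|x\|^{-d\varepsilon}.$$

Suppose the theorem fails. There are only countably many rational subspaces, so we can choose solutions with $\|x_i\|\to\infty$ such that each proper subspace contains only finitely many of them. Faithfulness gives (a).

Along a subsequence, the quantities $1-w_i^{-1}\log|\beta_i(\lambda_j)|$ and $-w_i^{-1}\log\|x_i^{(l)}\|_p$ converge in $[0,\infty]$. The sum of their limits, with weights $1$ and $dN_l$ respectively, is at least $dN+d\varepsilon$. Choose finite $\mu_j,\nu_{p,l}$ strictly below the positive limits, and equal to zero for the zero limits, keeping the weighted sum above $dN$. Then (b) holds for large $i$, contradicting Proposition 6. ∎

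## 4. A zero estimate

Let $U$ be a smooth irreducible closed subvariety of a complex affine space, of dimension $s\ge0$. Assume that $s$ of the coordinates, $t=(t_1,\dots,t_s)$, define an étale map to $\mathbb A^s$. Put $\partial_j=\partial/\partial t_j$. Fix a finite-dimensional space $\mathcal W$ of closed regular 1-forms on $U$.

Let $\omega_1,\dots,\omega_m\in\mathcal W$, and let $T,d_1,\dots,d_m$ be positive integers. Write $X_1,\dots,X_m$ for the coordinates on $\mathbb A^m$. At a point $q\in U\times\mathbb A^m$ we use the analytic coordinates
$$\tau_j=t_j-t_j(q),\qquad u_i=X_i-X_i(q)-\int_q\omega_i .$$
Their coordinate vector fields are the commuting algebraic fields
$$\partial_j+\sum_i\omega_i(\partial_j)\frac{\partial}{\partial X_i}\quad(1\le j\le s),\qquad\frac{\partial}{\partial X_i}\quad(1\le i\le m).\tag{2}$$

For $I\in\mathbb N^m$, put $\langle I\rangle=\sum I_i/d_i$. The monomial $\tau^\alpha u^I$ and the corresponding derivative have **weight** $|\alpha|/T+\langle I\rangle$. The **index** of a function at $q$ is the least weight occurring in its Taylor series.

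**Proposition 8.** *There is a constant $c=c(U,\mathcal W)$, and for each $m\ge1$ and $0<\delta<1$ a number $\Delta\ge2$, with the following property. Let $0<\theta\le1$, and assume:*

1. *$T/d_1$ and all the ratios $d_i/d_{i+1}$ exceed $\Delta$.*
2. *Each $\omega_i$ has a nonzero period on the smooth locus of each irreducible curve of degree at most $\Delta$ in $U$.*
3. *Each map $(y,X)\mapsto(y,X_i)$ is injective on the finite set $\Sigma\subset U\times\mathbb A^m$.*
4. *Some nonzero $P\in\mathbb C[t,X]$ has index at least $\theta+\delta$ at each point of $\Sigma$, and involves only monomials $t^\alpha X^J$ with $|\alpha|\le\delta T/(m+s)$ and $\langle J\rangle\le1$.*

*Then $|\Sigma|\,\theta^{m+s}\le c(m+s)^s$.*

*Proof.* Put $r=m+s$. For $0\le j\le r$, let $\mathcal F_j$ be the set of derivatives of $P$ of weight at most $j\delta/r$. Let $Z_j$ be their common zero locus.

Each field in (2) raises the degree in the affine coordinates of $U$ by a bounded amount, and preserves the condition $\langle J\rangle\le1$. So the members of $\mathcal F_r$ have degree at most $c_0T$ on $U$, for a positive integer $c_0=c_0(U,\mathcal W)$. Take
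$$\Delta=2(r^2/\delta)^r\,r!\,c_0^s\deg U .$$

**Step 1. Each irreducible curve $C\subset Z_r$ lies in a fibre of some map $(y,X)\mapsto(y,X_i)$.**

Choose nested irreducible components of $Z_r\subset\dots\subset Z_0$ containing $C$. Their dimensions lie between $1$ and $r-1$. Hence some $W\supset C$ is a component of both $Z_j$ and $Z_{j+1}$. Let $(\mathcal O,\mathfrak p)$ be the local ring of $U\times\mathbb A^m$ at the generic point of $W$, and let $\ell$ be the length of $\mathcal O/(\mathcal F_j)$.

Call a pair of index sets $(A',B')$ *admissible* if the $dt_a$ for $a\in A'$ and the $du_i=dX_i-\omega_i$ for $i\in B'$ form a basis of $\Omega_{\mathbb C(W)/\mathbb C}$. We claim that then
$$\ell\ge(\delta/r^2)^r\,T^{s-|A'|}\prod_{i\notin B'}d_i.\tag{3}$$

The remaining fields in (2), call them $\nabla_a$, form a basis of the normal space to $W$. Choose generators $z_a$ of $\mathfrak p$ with $\nabla_az_{a'}\equiv\delta_{aa'}\pmod{\mathfrak p}$. Consider the multi-indices $\kappa$ for these fields whose entries are at most $\delta T/r^2$ or $\delta d_i/r^2$, according to the field. Order them by increasing total degree, and impose the conditions $\nabla^\kappa f\in\mathfrak p$ one at a time.

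By Leibniz's rule this gives a descending chain of ideals. They all contain $\mathcal F_j$, because $W\subset Z_{j+1}$. Each step is strict, as the element $z^\kappa$ shows. Counting the multi-indices proves (3).

Let $W_U$ be the closure of the projection of $W$ to $U$, and let $e=\dim W_U$. Let $(X_i)_{i\in B}$ be a transcendence basis of $\mathbb C(W)$ over $\mathbb C(W_U)$. The members of $\mathcal F_j$ are sections of $\mathcal L=\mathcal O(c_0T,d_1,\dots,d_m)$ on $\overline U\times(\mathbb P^1)^m$. Bézout's inequality gives
$$\ell\cdot\deg_{\mathcal L}\overline W\le\mathcal L^r\le r!\,(c_0T)^s\deg U\prod_i d_i .$$
(Cut by $\operatorname{codim}W$ general linear combinations of $\mathcal F_j$, discarding at each stage the components that do not contain $W$. Since $\mathcal O$ is regular, $W$ occurs with multiplicity at least $\ell$.)

The projection formula gives $\deg_{\mathcal L}\overline W\ge T^e\deg W_U\prod_{i\in B}d_i$. Together with (3), this yields
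$$T^e\deg W_U\prod_{i\in B}d_i\le\Delta\,T^{|A'|}\prod_{i\in B'}d_i\tag{4}$$
for every such $B$ and every admissible $(A',B')$.

Choose $A$ so that $(dt_a)_{a\in A}$ is a basis of $\Omega_{\mathbb C(W_U)/\mathbb C}$. Then $(A,B')$ is admissible for every transcendence basis $B'$. We draw three conclusions from (4).

- Taking $B'=B$ gives $\deg W_U\le\Delta$.
- For $i\notin B$, the function $X_i$ is algebraic over $\mathbb C(W_U)$. Otherwise two transcendence bases would differ by one exchange, and (4) would contradict assumption 1.
- For $i\notin B$, we have $du_i=0$ on $W$. Indeed, by the previous point $du_i$ is a combination of the $dt_a$, $a\in A$. If it were nonzero, some pair $(A\setminus\{a\},B\cup\{i\})$ would be admissible. Then (4) would give $T\le\Delta d_i$.

Next, $B\ne\{1,\dots,m\}$. Otherwise $W=W_U\times\mathbb A^m$. Since $W\subset Z_1$, the expansion of $P$ over a point of $W_U$ would then vanish to order greater than $\delta T/r$ in $\tau$, identically in $u$, and hence identically in $X$. This contradicts the bound on $\deg_tP$.

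Choose $i\notin B$. Taking the normalized trace of $dX_i=\omega_i$ shows that $\omega_i|_{W_U}$ is the differential of a rational function. If $e\ge1$, a general linear section of $W_U$ gives a curve of degree at most $\Delta$ on which $\omega_i$ is exact, contrary to assumption 2. Thus $W_U$ is a point and $dX_i=0$ on $W$. This proves Step 1.

**Step 2. A nef divisor.**

Let $\mathcal X_0$ be the normalization in $\mathbb C(X)$ of the projective space with coordinates $(1:X_1^{d_1}:\dots:X_m^{d_m})$. It contains $\mathbb A^m$. The pullback $\mathcal M_0$ of $\mathcal O(1)$ is ample, and $\mathcal M_0^m=\prod d_i$.

If $\langle J\rangle\le1$, every valuation satisfies $\operatorname{ord}X^J\ge\min(0,\min_i d_i\operatorname{ord}X_i)$. So $X^J$ is a section of $\mathcal M_0$. The members of $\mathcal F_r$ are therefore sections of the ample bundle $\mathcal M=\mathcal O(c_0T)\boxtimes\mathcal M_0$ on $\overline U\times\mathcal X_0$.

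At each $q\in\Sigma$, the ideal $(\tau_1^T,\dots,\tau_s^T,u_1^{d_1},\dots,u_m^{d_m})$ has finite colength, so it comes from an algebraic ideal. Its multiplicity is $T^s\prod d_i$. Blow up these ideals, and let $\mathcal E$ be the Cartier divisor they define on the blow-up. We claim that $\mathcal M-\theta\mathcal E$ is nef.

Its degree is positive on contracted curves and on curves disjoint from $\mathcal E$. Any other irreducible curve is the strict transform $\widetilde C$ of a curve $C$ meeting $\Sigma$. Then
$$\mathcal E\cdot\widetilde C=\sum\min_{j,i}\big(T\operatorname{ord}\tau_j,\ d_i\operatorname{ord}u_i\big),$$
summed over the branches of $C$ at points of $\Sigma$.

Every member of $\mathcal F_r$ has index at least $\theta$ on $\Sigma$. If one of them is nonzero on $C$, counting its zeros gives $\mathcal M\cdot C\ge\theta\,\mathcal E\cdot\widetilde C$.

Otherwise Step 1 and assumption 3 show that $C$ projects to a point of $U$ and contains exactly one $q\in\Sigma$. On $C$ we then have $u_i=X_i-X_i(q)$ for all $i$. Choosing $X_i$ nonconstant on $C$ gives
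$$\mathcal E\cdot\widetilde C\le d_i\deg(X_i|_C)\le\mathcal M\cdot C .$$
This proves the claim.

A nef divisor has nonnegative top self-intersection, and $-(-\mathcal E)^r$ is the sum of the multiplicities of the ideals [Laz, §§1.4, 1.6]. Hence
$$0\le(\mathcal M-\theta\mathcal E)^r=\Big(\binom rs c_0^s\deg U-\theta^r|\Sigma|\Big)T^s\prod_i d_i .$$
The proposition follows. ∎

## 5. Coordinates and division points

From now on we work under the hypotheses of Proposition 6. Rescale the $\lambda_j$ so that $\Lambda\subset\bigoplus\mathbb Z\lambda_j$.

For each factor $G_l$, let $V_l$ be its maximal vector subgroup. Embed the semi-abelian variety $A_l=G_l/V_l$ in a projective space over $\mathbb Q$. Choose an affine neighbourhood $U_l\subset A_l$ of $0$, of the form $\{F_l\ne0\}$ in the projective closure.

After shrinking, $U_l$ has a standard smooth presentation over $\mathbb Q$. This means that it is defined in an affine space by equations whose Jacobian, with respect to all but $\dim A_l$ of the coordinates, is square and invertible on $U_l$. The $V_l$-torsor $G_l\to A_l$ has a section over the affine variety $U_l$.

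Taking products, we obtain $A=G/V$ of dimension $s$, an open set $U$ with étale coordinates $t$, and a section $\sigma:U\to G$. All are defined over $\mathbb Q$. Write $\bar g$ for the image of $g$ in $A$, and $G^\circ$ for the preimage of $U$. The formula
$$g=\sigma(\bar g)+\eta(g),\qquad\eta(g)\in V=\operatorname{Lie}V,$$
identifies $G^\circ$ with $U\times V$. Norms $\|g\|_v$ and the logarithmic height $h(g)$ refer to these affine coordinates.

View a linear form $\beta$ on $\operatorname{Lie}G$ as an invariant differential, and put $\omega_\beta=\sigma^*\beta$. These closed forms make up our space $\mathcal W$. On $G^\circ$,
$$\beta=\omega_\beta+d(\beta\circ\eta).\tag{5}$$
For $g\in G^\circ$, define a power series in $\tau=t-t(\bar g)$ by
$$f_{\beta,g}(\tau)=-\beta(\eta(g))+\int_{\bar g}\omega_\beta .$$
It is a sum over the $k$ factors. The $l$-th summand depends only on the $l$-th components of $\beta$, $g$ and $\tau$.

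**Lemma 9.** *There are constants $c$ and $c_v\ge1$, with $c_v=1$ for almost all places $v$ of $\mathbb Q$, such that the following holds. Let $g\in G^\circ(\mathbb C_v)$ and put $R=R_v(g)=c_v\max(1,\|g\|_v)^c$. Then $\|g\|_v\le R$, and for $x\in\mathbb Q^n$ the coefficients $f_\alpha$ of $f_{\beta_x,g}$ satisfy*
$$|f_0|_v\le R\|x\|_v,\qquad|\alpha_jf_\alpha|_v\le R^{|\alpha|}\|x\|_v\quad(1\le j\le s).$$
*If $v=\infty$, the local inverse $y(\tau)\in U$ of $\tau$ is holomorphic on $\|\tau\|\le1/R$, with $\|y(\tau)\|\le R$. Its lifts $z(\tau)$ to $\operatorname{Lie}A_{\mathbb C}\simeq\mathbb C^s$ satisfy $\|z(\tau)-z(0)\|\le1$ there.*

*Proof.* The Taylor coefficients at $\bar g$ of the equations of $U$, and the entries of the inverse Jacobian, are values of finitely many fixed polynomials over $\mathbb Q$. The contraction proof of the implicit function theorem therefore gives $y(\tau)$ on an open polydisc of radius $1/R$, with $\|y(\tau)-\bar g\|_v\le1$, for an $R$ of the stated form.

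After enlarging $R$, the functions $\omega_{\beta_x}(\partial_j)=\partial f/\partial\tau_j$ are bounded there by $R\|x\|_v$. Cauchy's inequalities give the coefficient bounds. The components of $dz$ are fixed regular forms on $U$, so one further enlargement of $R$ gives the last assertion. ∎

We take $c_v\ge2$ for $v\in S\cup\{\infty\}$.

Choose a $\mathbb Z$-basis $e_1,\dots,e_N$ of $\Lambda$ made of bases of the $\Lambda_l$. For $K\ge2$ a power of 2, put
$$\Gamma=\Big\{\exp\Big(K^{-1}\sum k_je_j\Big):k_j\in\mathbb Z,\ |k_j|\le c'K\Big\}.$$
Here $0<c'<1/2$ is fixed so small that $\Gamma\subset G^\circ$ for every $K$. The listed points are distinct. They are algebraic because $K\Gamma\subset Y$. Moreover $\Gamma=\prod_l\Gamma_l$, with $|\Gamma_l|\asymp K^{N_l}$.

**Lemma 10.** *There is an integer $c_1\ge1$ such that $h(g)\ll(\log K)^{c_1}$ for $g\in\Gamma$. Every Galois conjugate of $g$ has the form $\exp(K^{-1}\sum k_j\lambda_j)$ with integers $k_j=O(K)$.*

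*Proof.* Over $\overline{\mathbb Q}$, use Serre's compactification of $G$ as a bundle of products of projective lines over its abelian quotient [Se2]. Multiplication by 2 extends to it. Let $G_\infty$ be the boundary, and let $\Theta$ be the pullback of a sufficiently ample symmetric divisor, so that $G_\infty+\Theta$ is ample.

The divisor $[2]^*G_\infty-G_\infty$ is effective and supported on the boundary, and $[2]^*\Theta\sim4\Theta$. So an associated height $h_G\ge1$ satisfies $h_G(g)\le h_G(2g)+O(1)$ on $G$. Hence $h_G(\exp(e_j/2^i))\ll i$ for $i\ge1$.

Since addition and subtraction are morphisms, $h_G(g\pm g')\ll h_G(g)+h_G(g')$. By binary expansion, each $g\in\Gamma$ is a signed sum of $O(\log K)$ points $\exp(e_j/2^i)$ with $2^i\le K$. Adding them along a balanced binary tree gives $h_G(g)\ll(\log K)^{c_1}$. Also $h\ll h_G$ on $G^\circ$.

The Galois group acts on $Y$ through a finite quotient. So if $g'$ is a conjugate of $g$, then $Kg'=\exp\lambda$ for some $\lambda\in\Lambda$ with coordinates $O(K)$. Thus $g'=\exp((\lambda+\lambda')/K)$ with $\lambda'\in\ker\exp$. Reduce $\lambda'$ modulo $K\ker\exp$. ∎

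**Lemma 11.** *Fix $K$ and $\Delta$. For all large $i$, the map $g\mapsto(\bar g,\beta_i(\eta(g)))$ is injective on $\Gamma$, and $\omega_{\beta_i}$ satisfies assumption 2 of Proposition 8.*

*Proof.* If $g\ne g'$ and $\bar g=\bar g'$, then $K(\eta(g)-\eta(g'))$ is a nonzero element of $\Lambda$. Only finitely many such elements occur, so (a) gives injectivity.

For an irreducible curve $C\subset U_{\mathbb C}$, consider the image of
$$\sigma_*:H_1(C_{\rm reg},\mathbb Z)\to H_1(G(\mathbb C),\mathbb Z)=\ker\exp\subset\Lambda .$$
This image is nonzero. Otherwise all invariant forms of $A$ would have zero periods on $C_{\rm reg}$. The projection of $C$ to the abelian quotient would be constant, so a translate of $C$ would lie in a torus. Each character would have a logarithmic differential without residues on that curve, and so would be constant. This is impossible.

The smooth loci of the irreducible curves of degree at most $\Delta$ form a constructible family. By Hardt's theorem [BCR, Thm. 9.3.2], this family is topologically trivial over each of finitely many path-connected pieces of its parameter space. So only finitely many images occur. Choose a nonzero $\lambda$ in each. Then $\beta_i(\lambda)$ is a period of $\omega_{\beta_i}$ on the corresponding curves, and (a) applies. ∎

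## 6. Proof of Proposition 6

Suppose that $\sum_j\mu_j+\sum_{p,l}N_l\nu_{p,l}>N$.

### 6.1 Parameters

Order the $\lambda_j$ so that the numbers $\mu_{\infty,j}:=\mu_j$ are nonincreasing. For $p\in S$, let $\mu_{p,1}\ge\dots\ge\mu_{p,N}$ be the numbers $\nu_{p,l}$, each repeated $N_l$ times. Fix $0<\gamma<1/2$ with $(1-2\gamma)\sum_{v,j}\mu_{v,j}>N$.

For $\kappa>0$, define $\theta_0<\theta_1<\dots<\theta_N<1$ by
$$\theta_0=e^{-\kappa(N-\gamma)},\qquad\theta_j=e^{-\kappa(N-j+\gamma)}\quad(1\le j\le N).$$
For $v\in S\cup\{\infty\}$, let $\varphi_v$ be the continuous function on $[0,\infty)$ that vanishes on $[\theta_N,\infty)$, has slope $-\mu_{v,j}$ on $[\theta_{j-1},\theta_j]$, and has slope $-\mu_{v,1}$ on $[0,\theta_0]$. Put $\varphi=\sum_v\varphi_v$.

We have $\varphi(\theta_0)\ge\kappa(1-2\gamma)\sum\mu_{v,j}-O(\kappa^2)$ and $1-\theta_0\le\kappa N$. Also $\sum_v\mu_{v,1}>1$. We can therefore fix $\kappa$ and $\varepsilon_0>0$ such that
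$$\varphi(y)\ge1-y+\varepsilon_0\qquad(0\le y\le\theta_0).\tag{6}$$
Fix $\theta$ with $e^{-\kappa N}<\theta<\theta_0$, and put $\delta=\theta_0-\theta$.

**All implied constants below depend only on the data fixed so far.** The remaining choices are made in this order.

1. Take a large integer $m$. Let $K$ be the power of 2 with $e^{\kappa m}/2<K\le e^{\kappa m}$, and take $\Delta$ from Proposition 8.
2. Select $m$ terms of the sequence, renamed $x_1,\dots,x_m$, that satisfy Lemma 11 and have $w_1>\Delta m^{c_1+1}$ and $w_{i+1}>\Delta w_i$.
3. Take a sufficiently large multiple $H$ of $m^{c_1+3}w_1\cdots w_m$, and put
$$d_i=H/w_i,\qquad T=H/m^{c_1+1},\qquad D=T/m^2 .$$

Then assumption 1 of Proposition 8 holds, $\sum d_i\le T$, and $\sum w_iI_i=H\langle I\rangle$.

Let $\mathcal V$ be the space with basis the monomials $t^\alpha X^J$, where $|\alpha|\le D$ and $\langle J\rangle\le1$. Let $M=\dim\mathcal V$. For large $H$ we have $M\le e^T$.

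For fixed $y>0$, we have $\#\{I:\langle I\rangle\le y\}\sim y^m\prod d_i/m!$ as $H\to\infty$. Also $K^{N-j}\theta_j^m\le e^{-\kappa\gamma m}$ for $j\ge1$. Therefore
$$\sum_{j=1}^NK^{N-j}H^s\,\#\{I:\langle I\rangle\le\theta_j\}\ll m^{s(c_1+3)}e^{-\kappa\gamma m}M .\tag{7}$$
Any fixed multiple of this quantity is at most $M/m$ once $m$ is large.

### 6.2 A nonzero determinant

Put $f_g=(f_{\beta_1,g},\dots,f_{\beta_m,g})$. Obtain $\tilde f_g$ by keeping, in the $i$-th component, only the terms of degree at most $n_i=\lfloor T/d_i\rfloor$. Write $P^{[I]}=\partial_X^IP/I!$.

For $g\in\Gamma$ and $|\alpha|/T+\langle I\rangle<\theta_0$, define a linear form on $\mathcal V$, called a *row*, by
$$r_{g,\alpha,I}(P)=[\tau^\alpha]\,P^{[I]}\big(t(\bar g)+\tau,\ f_g(\tau)\big).$$
Define $\tilde r_{g,\alpha,I}$ in the same way, using $\tilde f_g$.

A polynomial killed by all the rows $r_{g,\alpha,I}$ has index at least $\theta+\delta$ at every point $(\bar g,f_g(0))$. For large $m$ we have $D\le\delta T/(m+s)$, while $|\Gamma|\theta^m$ grows exponentially in $m$. By Lemma 11 and Proposition 8, such a polynomial is zero. So the rows span $\mathcal V^\vee$.

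List the rows by nondecreasing weight, and keep each one that is independent of its predecessors. This selects $M$ rows. Their determinant in the monomial basis is a nonzero algebraic number $\mathfrak D$.

Replacing $f_g$ by $\tilde f_g$ changes $u_i$ by a series in $\tau$ of order greater than $T/d_i$. Hence $\tilde r_{g,\alpha,I}-r_{g,\alpha,I}$ is a combination of rows of strictly smaller weight. These are in turn combinations of earlier selected rows. Thus **the selected truncated rows have the same determinant $\mathfrak D$.**

Below, $\sum_{\rm rows}$ is the sum over the $M$ selected triples $(g,\alpha,I)$.

### 6.3 Two elementary estimates

Give $\mathcal V$ the Hermitian norm over $\mathbb C$ and the maximum norm over $\mathbb C_p$, both in the monomial basis.

**Lemma 12.** *Let $\mathcal V'\subset\mathcal V$ have codimension at most $M/m$. Suppose the linear forms $r_1,\dots,r_M$ have norms at most $C_j$ on $\mathcal V$, and at most $C_je^{-B_j}$ on $\mathcal V'$, where $0\le B_j\le B$. Then*
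$$|\det(r_j)|\le M!\,e^{BM/m}\prod_jC_je^{-B_j}.$$

*Proof.* Extend an orthonormal basis of $\mathcal V'$ to one of $\mathcal V$. Over $\mathbb C_p$, this is done by Gaussian elimination with pivots of maximal absolute value. The change of basis has determinant of absolute value 1. In each term of the expanded determinant, at most $M/m$ factors come from columns outside $\mathcal V'$. ∎

The next lemma passes smallness from coarse clusters to finer ones.

**Lemma 13.** *Let $v\in S\cup\{\infty\}$. Let $0=j_0<\dots<j_q=N$ be such that $\mu_{v,j}$ has a constant value $\nu_l$ for $j_{l-1}<j\le j_l$. Let $\mathfrak A$ be a commutative normed algebra. Let $Q\in\mathfrak A[X]$ involve only monomials with $\langle J\rangle\le1$, with coefficients of norm at most $C$.*

*Suppose $a_0,\dots,a_q\in\mathfrak A^m$ and $B_1,\dots,B_m\ge1$ satisfy $a_q=0$ and, for $1\le l\le q$,*
$$\|a_{l-1,i}-a_{l,i}\|\le B_ie^{-\nu_lw_i},\qquad\|Q^{[I]}(a_l)\|\le Ce^{-H\varphi_v(0)}\ \text{ if }\langle I\rangle\le\theta_{j_l}.$$
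*Put $\Pi=\prod_i(4B_i)^{d_i}$. Then, for every $I$,*
$$\|Q^{[I]}(a_0)\|\le C\,\Pi^q\,e^{-H\varphi_v(\langle I\rangle)}.$$

*Proof.* We show by descending induction on $l$ that $\|Q^{[I]}(a_l)\|\le C\Pi^{q-l}e^{-H\varphi_v(\langle I\rangle)}$. For $l=q$, use the hypothesis if $\langle I\rangle\le\theta_N$, and the coefficient bound otherwise.

Now pass from $l$ to $l-1$. If $l>1$ and $\langle I\rangle\le\theta_{j_{l-1}}$, the hypothesis suffices. Otherwise $\varphi_v$ has slope at least $-\nu_l$ to the right of $\langle I\rangle$. So for $J\ge I$,
$$\varphi_v(\langle J\rangle)+\nu_l(\langle J\rangle-\langle I\rangle)\ge\varphi_v(\langle I\rangle).$$
Use this in Taylor's formula
$$Q^{[I]}(a_{l-1})=\sum_{J\ge I}\binom JI\,Q^{[J]}(a_l)\,(a_{l-1}-a_l)^{J-I}.$$
The last factor has norm at most $e^{-\nu_lH(\langle J\rangle-\langle I\rangle)}\prod B_i^{d_i}$. Both the number of terms and each binomial coefficient are at most $\prod2^{d_i}$. This completes the induction. ∎

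### 6.4 The archimedean place

Let $\iota:\overline{\mathbb Q}\to\mathbb C$ be any embedding. We prove
$$\log|\iota\mathfrak D|\le\sum_{\rm rows}\Big(H\big(1-\langle I\rangle-\varphi_\infty(\langle I\rangle)\big)+O\big(T\log R_\infty(\iota g)\big)\Big)+O(MH/m).\tag{8}$$

The number $\iota\mathfrak D$ is the determinant of the untruncated rows at the points $\iota g$. Replace $\beta_i$ by $\beta_i'=e^{-w_i}\beta_i$, which has norm $O(1)$. Call the new rows $r'$ and the new determinant $\mathfrak D'$. An entry with row index $I$ and column exponent $J$ is divided by $e^{H(\langle J\rangle-\langle I\rangle)}$. Since $\langle J\rangle\le1$,
$$\log|\iota\mathfrak D|\le\log|\mathfrak D'|+H\sum_{\rm rows}(1-\langle I\rangle).\tag{9}$$

The meromorphic function $\Psi_i(z)=\beta_i'(z)-\beta_i'(\eta(\exp z))$ on $\operatorname{Lie}G_{\mathbb C}$ is invariant under $\operatorname{Lie}V_{\mathbb C}$. It therefore descends to $\operatorname{Lie}A_{\mathbb C}=\mathbb C^s$. By (5), it is a primitive of the pullback of $\omega_{\beta_i'}$.

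Lift the exponential of each $A_l$ to a vector $\Theta_l$ of entire projective coordinates without common zeros. Let $\vartheta$ be a sufficiently high fixed power of $\prod_lF_l(\Theta_l)$. Then $\vartheta\cdot(t_j\circ\exp)$ and $\vartheta\Psi_i$ are entire, and are $O(1)$ on fixed compact sets.

On a fixed compact set, $|\vartheta(z)|^{-1}$ is bounded by a polynomial in the norm of $\exp z$, whenever $\exp z\in U$. To see this, note that the $(\deg F_l)$-th power of each projective coordinate, divided by $F_l$, is a regular function on $U_l$.

For $P\in\mathcal V$, put
$$Q(z,X)=\vartheta(z)^{D+d_1}P\big(t(\exp z),\ X+\Psi(z)\big).$$
Since $P$ has total degree at most $d_1$ in $X$, the coefficients of $Q$ are entire. On a fixed compact set they are bounded by $e^{O(T)}\|P\|$.

By Lemma 10, write $\iota g=\exp\zeta_0$, where
$$\zeta_l=K^{-1}\sum_{j>l}k_j\lambda_j\quad(0\le l\le N),\qquad k_j\in\mathbb Z,\quad k_j=O(K).$$
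Put $a_l=-(\beta_i'(\zeta_l))_{i\le m}$. As $g$ varies, $a_l$ takes $O(K^{N-l})$ values. Its coordinates are $O(1)$, and (b) gives
$$|a_{l-1,i}-a_{l,i}|\ll e^{-\mu_lw_i}.$$
Fix $\rho=O(1)$ such that the images of all the $\zeta_0$ in $\mathbb C^s$ have norm at most $\rho-1$.

Define $\mathcal V'$ by the following conditions. For $1\le l\le N$, every value of $a_l$, and every $I$ with $\langle I\rangle\le\theta_l$, the function $Q^{[I]}(z,a_l)$ must vanish at $z=0$ to order greater than $2H\varphi_\infty(0)$. Each function contributes $O(H^s)$ linear conditions. By (7), $\mathcal V'$ has codimension at most $M/m$.

Let $P\in\mathcal V'$ have norm at most 1. Schwarz's lemma on the polydisc of radius $2\rho$ bounds each of these functions by $e^{O(T)-H\varphi_\infty(0)}$ on $\|z\|\le\rho$. Apply Lemma 13 with $j_l=l$, in the algebra of bounded holomorphic functions on the smaller polydisc. It gives
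$$|Q^{[I]}(z,a_0)|\le e^{O(T)-H\varphi_\infty(\langle I\rangle)}\qquad(\|z\|\le\rho).$$

Let $z(\tau)$ be the lift in Lemma 9 that starts at the image of $\zeta_0$. We have $a_{0,i}+\Psi_i(z(\tau))=f_{\beta_i',\iota g}(\tau)$, because both sides have the same differential and the same value at $0$. Hence
$$r'_{\iota g,\alpha,I}(P)=[\tau^\alpha]\ \vartheta(z(\tau))^{-D-d_1}Q^{[I]}(z(\tau),a_0).$$
By Cauchy's inequality, this row has norm at most $R_\infty(\iota g)^{O(T)}e^{-H\varphi_\infty(\langle I\rangle)}$ on $\mathcal V'$. The same formula bounds its norm on $\mathcal V$ by $R_\infty(\iota g)^{O(T)}$. Since $\log M!\le MT\le MH/m$, Lemma 12 and (9) give (8).

### 6.5 The finite places

Let $\iota:\overline{\mathbb Q}\to\mathbb C_p$ be any embedding. Here we compute $\iota\mathfrak D$ with the truncated rows. Put $\ell_i=\operatorname{lcm}(1,\dots,n_i)$ and
$$E_p(g)=T\log R_p(g)+\sum_id_i\log|\ell_i|_p^{-1}.$$

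Fix $g\in\iota\Gamma$ and let $R=R_p(g)$. Give $\mathfrak A=\mathbb C_p[\tau]/(\tau_1,\dots,\tau_s)^{T+1}$ the norm
$$\Big\|\sum c_\alpha\tau^\alpha\Big\|=\max_\alpha|c_\alpha|_pR^{-|\alpha|}.$$
Write $\tilde f_g=\sum_l\tilde f_g^{(l)}$ according to the factors of $G$. Lemma 9 gives
$$\|t_j(\bar g)+\tau_j\|\le R,\qquad\|\tilde f^{(l)}_{g,i}\|\le R\,|\ell_i|_p^{-1}\,\|x_i^{(l)}\|_p .\tag{10}$$
Each truncated row at $g$ therefore has norm at most $e^{O(E_p(g))}$. By the ultrametric inequality, for every prime $p$,
$$\log|\iota\mathfrak D|_p\le\sum_{\rm rows}O\big(E_p(\iota g)\big),\tag{11}$$
with a constant independent of $p$.

Now let $p\in S$. Order the factors so that $\nu_{p,1}\ge\dots\ge\nu_{p,k}$, and put
$$j_l=N_1+\dots+N_l,\qquad a_l=\sum_{l'>l}\tilde f_g^{(l')}.$$
We use the subscripts $\le l$ and $>l$ for the corresponding groups of factors. The vector $a_l$ depends only on $g_{>l}$ and $\tau_{>l}$. There are $O(K^{N-j_l})$ possible values of $g_{>l}$.

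Define $\mathcal V'$ by the following conditions. For $1\le l\le k$, every $g_{>l}$, and every $I$ with $\langle I\rangle\le\theta_{j_l}$, we require
$$P^{[I]}\big(t_{\le l},\ t_{>l}(\bar g)+\tau_{>l},\ a_l\big)\equiv0\pmod{(\tau_{>l})^{T+1}}$$
identically in the variables $t_{\le l}$. Each such identity imposes at most $(T+1)^s$ linear conditions. By (7), $\mathcal V'$ has codimension at most $M/m$.

Let $P\in\mathcal V'$ have norm at most 1, and put $Q(X)=P(t(\bar g)+\tau,X)\in\mathfrak A[X]$. Its coefficients have norm at most $R^D$. It satisfies $Q^{[I]}(a_l)=0$ for $l\ge1$ and $\langle I\rangle\le\theta_{j_l}$.

By (10) and (b), Lemma 13 applies with $B_i=R|\ell_i|_p^{-1}$. Since $a_0=\tilde f_g$, the row $\tilde r_{g,\alpha,I}$ has norm at most $e^{O(E_p(g))-H\varphi_p(\langle I\rangle)}$ on $\mathcal V'$. Lemma 12 now gives
$$\log|\iota\mathfrak D|_p\le\sum_{\rm rows}\Big(-H\varphi_p(\langle I\rangle)+O\big(E_p(\iota g)\big)\Big)+O(MH/m).\tag{12}$$

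### 6.6 The product formula

Let $F$ be a number field containing the coordinates of all points of $\Gamma$. Then $\mathfrak D\in F^\times$. At each place $v$ of $\mathbb Q$, average over the embeddings $F\to\mathbb C_v$. Then sum over $v$, using (8) at infinity, (12) on $S$, and (11) elsewhere. By the product formula, the left sides sum to zero.

For each row, Lemma 10 shows that the terms $T\log R_v$ contribute
$$O\big(T(h(g)+1)\big)=O(Tm^{c_1})=O(H/m).$$
Since $\log\operatorname{lcm}(1,\dots,n)\ll n$, the denominators contribute
$$O\Big(\sum_id_i\log\ell_i\Big)=O\Big(\sum_id_in_i\Big)=O(mT)=O(H/m).$$
Every row has $\langle I\rangle<\theta_0$. So (6) gives
$$0\le H\sum_{\rm rows}\big(1-\langle I\rangle-\varphi(\langle I\rangle)\big)+O(MH/m)\le MH\big(-\varepsilon_0+O(1/m)\big).$$
This is false for large $m$. Proposition 6 follows, and with it all the results of Section 1. ∎

## References

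- [AB] B. Adamczewski, Y. Bugeaud, *On the complexity of algebraic numbers I. Expansions in integer bases*, Ann. of Math. 165 (2007), 547–565.
- [Ad] B. Adamczewski, *On the expansion of some exponential periods in an integer base*, arXiv:1205.0961.
- [BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
- [Ch] G. V. Chudnovsky, *Linear forms in logarithms of rational numbers: an ineffective measure with the best possible exponent*, arXiv:2611.30820.
- [CC1] G. V. Chudnovsky, D. V. Chudnovsky, *Irrationality exponents of real CM elliptic periods and powers of the lemniscate period*, arXiv:2610.31112.
- [CC2] G. V. Chudnovsky, D. V. Chudnovsky, *Linear forms in logarithms of algebraic numbers and the rank of conjugate tuples*, arXiv:2611.39117.
- [Co] A. Cobham, *Uniform tag sequences*, Math. Systems Theory 6 (1972).
- [EV] H. Esnault, E. Viehweg, *Dyson's lemma for polynomials in several variables (and the theorem of Roth)*, Invent. Math. 78 (1984).
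- [Fa] G. Faltings, *Diophantine approximation on abelian varieties*, Ann. of Math. 133 (1991).
- [Ga] É. Gaudron, *Mesures d'indépendance linéaire de logarithmes dans un groupe algébrique commutatif*, Invent. Math. 162 (2005).
- [HW] A. Huber, G. Wüstholz, *Transcendence and Linear Relations of 1-Periods*, Cambridge University Press, 2022.
- [KZ] M. Kontsevich, D. Zagier, *Periods*, in Mathematics Unlimited—2001 and Beyond, Springer, 2001, 771–808.
- [La] M. Laurent, *Sur quelques résultats récents de transcendance*, Astérisque 198–200 (1991), 209–230.
- [Laz] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.
- [LJZ] J. Liu, K. Jiang, P. Zhang, *Irrationality exponents of logarithms of positive rational numbers*, arXiv:2610.10192.
- [LS] P. Lairez, E. C. Sertöz, *Separation of periods of quartic surfaces*, arXiv:2011.12316.
- [Na] M. Nakamaye, *Dyson's lemma and a product theorem*, Invent. Math. 121 (1995).
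- [OA] OpenAI, *The irrationality exponent of π is 2*, preprint, 24 September 2026, github.com/openai/math.
- [Ph] P. Philippon, *Lemmes de zéros dans les groupes algébriques commutatifs*, Bull. Soc. Math. France 114 (1986).
- [Sc] W. M. Schmidt, *Norm form equations*, Ann. of Math. 96 (1972).
- [Se1] J.-P. Serre, *Algebraic Groups and Class Fields*, Springer, 1988.
- [Se2] J.-P. Serre, *Quelques propriétés des groupes algébriques commutatifs*, appendix to Astérisque 69–70 (1979).
- [TZ] K. Tent, M. Ziegler, *Computable functions of reals*, arXiv:0903.1384.
- [Wü] G. Wüstholz, *Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen*, Ann. of Math. 129 (1989).
- [Yo] M. Yoshinaga, *Periods and elementary real numbers*, arXiv:0805.0349.
- [Yu] Y.-K. Yu, *Ridout's theorem for π*, arXiv:2612.11441.
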